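\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.08in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[A counterexample to the heat-smoothing conjecture]
{A Counterexample to the Mendel--Naor Heat-Smoothing Conjecture for $K$-convex Spaces}
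\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mendel and Naor conjectured that, for every $K$-convex Banach space $X$, the
heat semigroup of the Hamming cube decays like $\e^{-ckt}$ on $X$-valued
functions with no Walsh coefficients below level $k$. We disprove this.
For each $p\in(1,\infty)\setminus\{2\}$ the conjecture fails for a quotient
of $\ell_p$. It also fails for a space of type $2$ and of cotype
$2+\varepsilon$ for every $\varepsilon>0$. The proof combines a
coefficient-preserving two-block lifting with an estimate that treats all
levels at once.

We also find the correct rates. Put $\sigma=\frac2\pi\arcsin|1-2/p|$.
For quotients of $\ell_p$, the optimal decay in $L_p$ for $t\le1$ is
$\exp(-\Theta(kt^{1/(1-\sigma)}))$ up to a constant factor, the optimal lower
bound for the Laplacian on the $k$th tail space has order $k^{1-\sigma}$, and
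the optimal Bernstein--Markov constant in degree $k$ has order $k^{1+\sigma}$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The heat-smoothing problem has its roots in the local theory of Banach spaces.
In 1982 Pisier proved that a Banach space $X$ is $K$-convex exactly when it
has nontrivial type. His proof shows that for such $X$ the heat semigroup of
the cube $\Omega_n=\{-1,1\}^n$ extends holomorphically to a sector, uniformly
in $n$ \cite{Pisier82}. Here a function $F:\Omega_n\to X$ is expanded in Walsh
monomials $x^S=\prod_{j\in S}x_j$, and
\[
 F=\sum_S\widehat F(S)x^S,\qquad
 \Delta F=\sum_S|S|\widehat F(S)x^S,\qquad
 \e^{-t\Delta}F=\sum_S\e^{-t|S|}\widehat F(S)x^S .
\]
The \emph{tail space} $L_q^{\ge k}(\Omega_n;X)$ consists of the functions
with $\widehat F(S)=0$ for $|S|<k$, equipped with the $L_q$ norm. Let
\[
 H_{X,q}(k,t):=\sup_{n\ge k}\ \sup_{0\ne F\in L_q^{\ge k}(\Omega_n;X)}
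 \frac{\|\e^{-t\Delta}F\|_q}{\|F\|_q}.
\]
If $X$ is a Hilbert space and $q=2$, then $H_{X,q}(k,t)=\e^{-kt}$ by
orthogonality.

Without orthogonality, the known rates are weaker for small $t$. For scalar
functions and $2\le q<\infty$, an argument of Meyer \cite{Meyer} gives the
bound $\exp(-ck\min\{t,t^2\})$; see \cite[Section~5]{MN}. Mendel and Naor
needed a vector-valued version for their construction of super-expanders. They
proved that for $K$-convex $X$ and $1<q<\infty$ there are $c,C,B>0$ such that
\begin{equation}\label{eq:MN}
 H_{X,q}(k,t)\le C\exp\bigl(-ck\min\{t,t^B\}\bigr).
\end{equation}
They conjectured that the exponent $B$ is unnecessary \cite[Section~5]{MN},
that is,
\begin{equation}\label{eq:conjecture}
 H_{X,q}(k,t)\le C\e^{-ckt}\qquad(k\ge1,\ t>0)
\end{equation}
with $c,C>0$ depending only on $X$ and $q$. This is the
\emph{heat-smoothing conjecture}. Heilman, Mossel and Oleszkiewicz proved
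scalar cases of it, including that of $\{-1,0,1\}$-valued functions
\cite{HMO}. Eskenazis and Ivanisvili improved the exponent in \eqref{eq:MN}
and proved \eqref{eq:conjecture} for functions of narrow spectrum \cite{EI}.

We show that the conjecture is false, even for uniformly convex spaces.
Throughout, $p\in(1,\infty)\setminus\{2\}$, and
\begin{equation}\label{eq:parameters}
 \omega:=\arcsin\Bigl|1-\frac2p\Bigr|\in\Bigl(0,\frac\pi2\Bigr),
 \qquad
 \sigma:=\frac{2\omega}{\pi}\in(0,1).
\end{equation}
Let $X_p$ be the $\ell_p$-sum of the countably many spaces $\ell_p^D/N$, where
$D\ge1$ and $N\subset\C^D$ is spanned by vectors with coordinates in
$\mathbb Q+i\mathbb Q$. This space is a quotient of $\ell_p$. Hence it is
uniformly convex and uniformly smooth, and in particular $K$-convex.

\begin{maintheorem}\label{thm:A}
Let $1\le q\le\infty$. If $t_k>0$ and $k^{1-\sigma}t_k\to0$, then
\[
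 H_{X_p,q}(k,t_k)\longrightarrow1 .
\]
Consequently, \eqref{eq:conjecture} fails for $X=X_p$ and every $q$.
\end{maintheorem}

The conjecture predicts that decay begins at time $1/k$. In $X_p$ there is no
decay before time $k^{\sigma-1}$. The next theorem gives the rate for all
$t\le1$. From now on $c$ and $C$ denote positive constants depending only
on~$p$.

\begin{maintheorem}\label{thm:B}
For all $k\ge1$ and $0<t\le1$,
\[
 c\exp\bigl(-Ckt^{1/(1-\sigma)}\bigr)
 \le H_{X_p,p}(k,t)\le
 \exp\bigl(-ckt^{1/(1-\sigma)}\bigr).
\]
The lower bound holds for $H_{X_p,q}$ with any $1\le q\le\infty$. The upper
bound holds for $H_{X,p}$ whenever $X$ is a quotient of $\ell_p$.
\end{maintheorem}

As $p$ varies, $1/(1-\sigma)$ takes every value in $(1,\infty)$. Thus every
$B>1$ is the optimal exponent in \eqref{eq:MN} for some uniformly convex $X$
and some $q$. No single exponent works for all $K$-convex spaces.

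Two inequalities for the Laplacian are studied alongside heat smoothing in
\cite{MN,EI}. The first concerns
\[
 \lambda_{X,q}(k):=\inf_{n\ge k}\ \inf_{0\ne F\in L_q^{\ge k}(\Omega_n;X)}
 \frac{\|\Delta F\|_q}{\|F\|_q}.
\]
Integrating \eqref{eq:conjecture} in $t$ would give
$\lambda_{X,q}(k)\gtrsim k$. This consequence fails too.

\begin{maintheorem}\label{thm:C}
For all $k\ge1$,
\[
 ck^{1-\sigma}\le\lambda_{X_p,p}(k)\le Ck^{1-\sigma}.
\]
The upper bound holds for $\lambda_{X_p,q}$ with any $1\le q\le\infty$. The
lower bound holds for $\lambda_{X,p}$ whenever $X$ is a quotient of $\ell_p$.
\end{maintheorem}

The second is the Bernstein--Markov inequality. Let $B_{X,q}(k)$ be the least
constant such that $\|\Delta F\|_q\le B_{X,q}(k)\|F\|_q$ for all $n$ and all
$F:\Omega_n\to X$ of degree at most $k$. This constant is $O(k^2)$ in every
Banach space, and it is $O(k^\alpha)$ for some $\alpha<2$ when $X$ is
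$K$-convex and $1<q<\infty$ \cite{EI}. For a Hilbert space and $q=2$ it equals
$k$. Every exponent between $1$ and $2$ occurs.

\begin{maintheorem}\label{thm:D}
For all $k\ge1$,
\[
 \frac1{120}\,k^{1+\sigma}\le B_{X_p,p}(k)\le\e^4\,k^{1+\sigma}.
\]
The lower bound holds for $B_{X_p,q}$ with any $1\le q\le\infty$. The upper
bound holds for $B_{X,p}$ whenever $X$ is a quotient of $\ell_p$.
\end{maintheorem}

The estimates valid for all quotients of $\ell_p$ follow the known
complex-analytic method of \cite{MN,EI}, and the same exponents occur in the
scalar estimates of \cite{EI}. The new part is the construction showing that
these exponents are attained. Our examples are vector-valued. We do not decide
the special case $X=\R$ of \eqref{eq:conjecture}, although
Remark~\ref{rem:scalar} rules out one natural approach to it.

\medskip
The construction bears some resemblance to the \emph{coefficient-ancestry} principle in
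Pellegrino and Teixeira's proof of polynomial growth of the complex
Bohnenblust--Hille constants \cite{PT}. They pass to two blocks of variables
and average over isometries, in such a way that the norm does not increase and
each new coefficient comes from exactly one old coefficient. They also
estimate all homogeneous levels together. Our aim is to
remove the low levels of a function at no cost in norm. The inequalities of
\cite{PT}, including its entropy contraction, are not used. There are three
ingredients.

\begin{itemize}[leftmargin=*,itemsep=0.55em,topsep=0.45em]
\item \textbf{Two-block lifting and coefficient recovery.}
Replace each coordinate $x_j$ by $x_jy_j$, as in classical transference, and
regard the result as a function of $x$ with values in a space of functions of
$y$. Then
\[
 \widehat f(S)x^S\longmapsto\bigl(\widehat f(S)y^S\bigr)x^S .
\]
For example, $ax_1+bx_1x_2$ becomes $(ay_1)x_1+(by_1y_2)x_1x_2$. Each vector
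coefficient records its own index $S$. Hence pairing it with a translate of a
function $g$ returns the single product $\pm\widehat f(S)\widehat g(S)$.

\item \textbf{Contractive removal of levels.}
Suppose that an average of such products over several pairs $(f,g)$ sums to
zero on each unwanted level. After a further average over permutations of the
coordinates, it vanishes for each individual $S$ on those levels. By the
previous item, the unwanted vector coefficients are then annihilated by all
the test functionals. Dividing by the common kernel of these functionals
deletes those coefficients. It does not increase the norm and it leaves the
functionals intact. The quotient of $\ell_p$ arises in this way.

\item \textbf{One transform for all levels.}
By duality, the required cancellation exists when the heat multiplier has no
extension of small norm from the tail to the low levels. We encode a
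multiplier $\mu$ by its Poisson average
\[
 \e^{-w}\sum_{j\ge0}\mu(j)\frac{w^j}{j!}.
\]
For $p=2$, the multiplier norm controls this function only on the positive
axis. For $p\ne2$, product test functions give control on the whole sector
$|\arg w|\le\omega$. The maximum principle then prevents the low levels from
being chosen independently of the high ones.
\end{itemize}

The relation between operators on $L_p$ and subspaces of quotients of $L_p$
goes back to Kwapie\'n \cite{Kwapien}. Extension theorems of the type behind
our duality step are due to Hernandez and Pisier; see \cite{Pisier10}. The
critical angle for the cube appears in Weissler's work on complex
hypercontractivity \cite{Weissler}. For the Ornstein--Uhlenbeck operator, the
angle $\omega$ and the forced holomorphy of uniformly bounded dilates of a
multiplier were found in \cite{GMMST,HMM}. Section~\ref{sec:poisson} is a
quantitative relative of that phenomenon. In the positive direction, Eskenazis
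and Ivanisvili proved the sharp scalar tail-space bound for the
Ornstein--Uhlenbeck operator on the real line \cite{EI2}.

The method of \cite{PT} was brought to the Hamming cube by Ivanisvili
\cite{Ivanisvili} and by Slote, Tseng and Volberg \cite{STV}. Those papers
bound coefficient norms of scalar functions, which is a different question
from the one treated here.

\medskip
\noindent\textbf{Notation and conventions.}
Banach spaces are complex. Forgetting the complex structure gives real
counterexamples. The cube carries the uniform probability measure, $xy$ is the
coordinatewise product, $p'=p/(p-1)$, and $\N_0=\{0,1,2,\dots\}$. We write
\[
 \mathcal S_\alpha:=\{0\}\cup\{z\ne0:|\arg z|\le\alpha\}.
\]
For $\mu:\N_0\to\C$, put $\mu(\Delta)F=\sum_S\mu(|S|)\widehat F(S)x^S$. Let
$\|\mu\|_{p,n}$ be the norm of $\mu(\Delta)$ on $L_p(\Omega_n;\C)$. It is
nondecreasing in $n$, and $|\mu(j)|\le\|\mu\|_{p,n}$ for $j\le n$. Set
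$\|\mu\|_{(p)}:=\sup_n\|\mu\|_{p,n}$. For $\Lambda\subset\N_0$ and
$m:\N_0\to\C$, define the \emph{extension norm}
\[
 \ext_p(m,\Lambda):=\inf\{\|\mu\|_{(p)}:\mu=m\text{ on }\Lambda\}.
\]
Finally, $m_t(j):=\e^{-tj}$ and $\Lambda_k:=\{k,k+1,\dots\}$.

\part{Heat smoothing on tail spaces}

\section{The holomorphic method and its exponent}\label{sec:classical}

We first derive the rate given by the classical method. Put
\[
 \varphi:=\frac\pi2-\omega=\frac\pi2(1-\sigma).
\]
By a theorem of Liskevich and Perelmuter \cite{LP}, every symmetric
submarkovian semigroup extends to a holomorphic contraction semigroup on $L_p$
in the sector $|\arg z|<\arccos|1-2/p|=\varphi$. For the cube this gives, by
continuity,
\begin{equation}\label{eq:LP}
 \|\e^{-z\Delta}\|_{L_p(\Omega_n)\to L_p(\Omega_n)}\le1
 \qquad(z\in\mathcal S_\varphi).
\end{equation}
By Fubini's theorem the same bound holds on $L_p(\Omega_n;\ell_p)$. Lifting
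functions point by point, it holds on $L_p(\Omega_n;X)$ for every quotient $X$
of $\ell_p$. The proof of Theorem~\ref{thm:A} will not use \eqref{eq:LP}.

We need two standard consequences of the maximum principle. In both, the
functions may take values in a Banach space.

\begin{lemma}\label{lem:sector}
Let $0<\alpha<\pi/2$, $\nu=\pi/(2\alpha)$ and $R,k>0$. Let $u$ be holomorphic
in a neighborhood of $\mathcal S_\alpha$. Suppose that $\|u\|\le1$ on
$\mathcal S_\alpha$ and $\|u\|\le\e^{-k}$ on
$\mathcal S_\alpha\cap\{|z|=R\}$. Then
\begin{align}
 \|u(x)\|&\le\exp\bigl(-k(x/R)^\nu\bigr)&&(0\le x\le R),\label{eq:inward}\\
 \|u(x)\|&\le\exp\bigl(-k(R/x)^\nu\bigr)&&(x\ge R).\label{eq:outward}
\end{align}
\end{lemma}

\begin{proof}
The functions $(z/R)^{\pm\nu}$ are purely imaginary on the two boundary rays
and have modulus one on the arc. Hence $u(z)\exp(k(z/R)^\nu)$ has norm at most
$1$ on the boundary of $\mathcal S_\alpha\cap\{|z|\le R\}$, and therefore
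inside. This is \eqref{eq:inward}.

For $\varepsilon>0$, the function $u(z)\exp(k(R/z)^\nu)(R/z)^\varepsilon$ has
norm at most $1$ on the boundary of $\mathcal S_\alpha\cap\{|z|\ge R\}$ and
tends to zero at infinity. Apply the maximum principle and let
$\varepsilon\downarrow0$ to get \eqref{eq:outward}.
\end{proof}

\begin{lemma}\label{lem:growth}
If $Q$ is a polynomial of degree at most $k$ and $\|Q\|\le1$ on $[0,L]$, then
\[
 \|Q(z)\|\le\Bigl(\frac{4|z|}L+3\Bigr)^k\qquad(z\in\C).
\]
\end{lemma}

\begin{proof}
Write $2z/L-1=(v+v^{-1})/2$ with $|v|\ge1$. Then $|v|\le4|z|/L+3$. As a
function of $v$, the expression $v^{-k}Q(z)$ is holomorphic for $|v|\ge1$,
including at infinity. It has norm at most $1$ on $|v|=1$, hence for all
$|v|\ge1$.
\end{proof}

\begin{proposition}\label{prop:classical}
There is $R=R(p)\ge1$ such that, for every quotient $X$ of $\ell_p$,
\[
 H_{X,p}(k,t)\le\exp\bigl(-k(t/R)^{1/(1-\sigma)}\bigr)
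 \qquad(k\ge1,\ 0<t\le R).
\]
\end{proposition}

\begin{proof}
Let $F\in L_p^{\ge k}(\Omega_n;X)$ have norm one, and put
$u(z)=\e^{-z\Delta}F$. Then $\|u\|_p\le1$ on $\mathcal S_\varphi$. Set
$R_0=\pi\cot\varphi$. The segment $R_0+i[-\pi,\pi]$ lies in
$\mathcal S_\varphi$. Thus $u$, viewed as a polynomial in $\zeta=\e^{-z}$, is
bounded by $1$ on the circle $|\zeta|=\e^{-R_0}$. It vanishes to order at
least $k$ at $\zeta=0$, so the Schwarz lemma gives
\[
 \|u(z)\|_p\le\e^{-k(\re z-R_0)}\qquad(\re z\ge R_0).
\]
With $R=(R_0+1)/\cos\varphi$, we get $\|u\|_p\le\e^{-k}$ on
$\mathcal S_\varphi\cap\{|z|=R\}$. Now apply \eqref{eq:inward}, noting that
$\pi/(2\varphi)=1/(1-\sigma)$.
\end{proof}

The exponent exceeds one because the sector is narrower than a half-plane. The
next two sections show that no other argument can avoid this loss.

\section{Two-block lifting and coefficient recovery}\label{sec:lifting}

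\subsection{Cancellation of individual coefficients}

For scalar functions $f,g$ on $\Omega_n$, define a linear functional on
multipliers by
\[
 \Phi_{f,g}(\mu):=\E\bigl[g\cdot\mu(\Delta)f\bigr]
 =\sum_S\mu(|S|)\widehat f(S)\widehat g(S).
\]
The pairing is bilinear.

\begin{lemma}\label{lem:cancellation}
Let $0<K<\ext_p(m,\Lambda)$. There are $n\ge1$, a finite set $I$, positive
weights $(\pi_i)_{i\in I}$ of sum one, and functions $f_i,g_i$ on $\Omega_n$
with $\|f_i\|_p\le1$ and $\|g_i\|_{p'}\le1$, such that the numbers
\[
 c_S:=\sum_{i\in I}\pi_i\widehat f_i(S)\widehat g_i(S)
\]
satisfy
\begin{equation}\label{eq:cancellation}
 c_S=0\quad\text{whenever }|S|\notin\Lambda,
 \qquad
 \Bigl|\sum_Sm(|S|)c_S\Bigr|>K .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: choice of the dimension.}
Let $V_n$ be the space $\C^{\{0,\dots,n\}}$ with the norm $\|\cdot\|_{p,n}$.
Let $W_n\subset V_n$ consist of the sequences vanishing on
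$\Lambda\cap\{0,\dots,n\}$, and let $\delta_n$ be the distance from the
restriction of $m$ to $W_n$.

Suppose that $\delta_n\le K$ for all $n$. Choose $\mu_n\in V_n$ that agrees
with $m$ on $\Lambda\cap\{0,\dots,n\}$ and has $\|\mu_n\|_{p,n}\le K$. Since
$|\mu_n(j)|\le K$, a subsequence converges pointwise to a sequence $\mu$, and
$\mu=m$ on $\Lambda$. For each fixed $n_0$ we have $\|\mu_n\|_{p,n_0}\le K$
when $n\ge n_0$, so $\|\mu\|_{p,n_0}\le K$. Hence $\ext_p(m,\Lambda)\le K$,
a contradiction. We may therefore fix $n$ with $\delta_n>K$.

\smallskip\noindent
\emph{Step 2: cancellation on each level.}
By the Hahn--Banach theorem there is $\Phi\in V_n^*$ with
\[
 \|\Phi\|=1,\qquad\Phi|_{W_n}=0,\qquad\Phi(m)=\delta_n .
\]
The set $\{\Phi_{f,g}:\|f\|_p\le1,\ \|g\|_{p'}\le1\}$ is compact and is
invariant under multiplication by unimodular scalars. By the definition of the
operator norm, it is a norming subset of the unit ball of $V_n^*$. As $V_n$ is
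finite-dimensional, its convex hull is the whole unit ball. Thus $\Phi$ is a
finite convex combination
\[
 \Phi=\sum_{i\in I}\pi_i\Phi_{f_i,g_i},
 \qquad\text{so that}\qquad
 \Phi(\mu)=\sum_S\mu(|S|)c_S .
\]

\smallskip\noindent
\emph{Step 3: cancellation of each coefficient.}
Applying the same permutation of coordinates to $f$ and $g$ changes neither
their norms nor $\Phi_{f,g}$. Replace each pair $(f_i,g_i)$ by its $n!$
permuted copies, each of weight $\pi_i/n!$. The functional $\Phi$ is
unchanged, and now $c_S$ depends only on $|S|$. If $j=|S|\notin\Lambda$, then
the indicator $\mathbf 1_{\{j\}}$ belongs to $W_n$, and
\[
 \binom njc_S=\Phi(\mathbf 1_{\{j\}})=0 .
\]
Together with $\Phi(m)=\delta_n>K$, this proves \eqref{eq:cancellation}.
\end{proof}

\subsection{Contractive removal of levels}

\begin{proposition}\label{prop:lifting}
Let $0<K<\ext_p(m,\Lambda)$. There are $n,D\ge1$, a quotient $Y$ of
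$\ell_p^D$, and a function $F:\Omega_n\to Y$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\widehat F(S)=0$ whenever $|S|\notin\Lambda$.
\item $\|\mu(\Delta)F(x)\|\le\|\mu\|_{(p)}$ for every multiplier $\mu$ and
every $x\in\Omega_n$. In particular, $\|F(x)\|\le1$.
\item $\|m(\Delta)F(x)\|\ge K$ for every $x\in\Omega_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the data given by Lemma~\ref{lem:cancellation}. Let $E$ be the space of
functions $h:I\times\Omega_n\to\C$ with the norm
\[
 \|h\|_E:=\Bigl(\sum_{i\in I}\pi_i\,\E_y|h(i,y)|^p\Bigr)^{1/p}.
\]
It is isometric to $\ell_p^D$ with $D=2^n|I|$. For $v\in\Omega_n$, define
\[
 \psi_v(h):=\sum_{i\in I}\pi_i\,\E_y\bigl[h(i,y)g_i(vy)\bigr].
\]
By H\"older's inequality, $\|\psi_v\|_{E^*}\le1$. Put
\[
 N:=\bigcap_{v\in\Omega_n}\ker\psi_v,\qquad Y:=E/N .
\]
Each $\psi_v$ induces a functional of norm at most one on $Y$.

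Define the two-block lift $G:\Omega_n\to E$ by
\[
 G(x)(i,y):=f_i(xy),
\]
and let $F$ be the composition of $G$ with the quotient map. The Walsh
coefficients of $G$ are
\[
 \widehat G(S)(i,y)=\widehat f_i(S)\,y^S .
\]
Since $\E_y[y^Sg_i(vy)]=\widehat g_i(S)v^S$, we obtain the recovery identity
\begin{equation}\label{eq:recovery}
 \psi_v\bigl(\widehat G(S)\bigr)=c_S\,v^S\qquad(v\in\Omega_n).
\end{equation}
If $|S|\notin\Lambda$, the right-hand side vanishes for every $v$. Hence
$\widehat G(S)\in N$, which proves (i).

Next, $(\mu(\Delta)G)(x)(i,y)=(\mu(\Delta)f_i)(xy)$. The uniform measure is
translation invariant and the quotient map is contractive, so
\[
 \|\mu(\Delta)F(x)\|_Y^p
 \le\sum_{i\in I}\pi_i\|\mu(\Delta)f_i\|_p^p
 \le\|\mu\|_{(p)}^p .
\]
This is (ii). Finally, \eqref{eq:recovery} with $v=x$ gives
\[
 \|m(\Delta)F(x)\|_Y
 \ge\Bigl|\sum_Sm(|S|)\,x^S\,\psi_x\bigl(\widehat G(S)\bigr)\Bigr|
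 =\Bigl|\sum_Sm(|S|)c_S\Bigr|>K .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:universal}
Proposition~\ref{prop:lifting} holds with $X_p$ in place of $Y$.
Consequently, for every $1\le q\le\infty$,
\begin{equation}\label{eq:transfer}
 H_{X_p,q}(k,t)\ge\ext_p(m_t,\Lambda_k),
 \qquad
 B_{X_p,q}(k)\ge\ext_p\bigl(j\mapsto j,\{0,\dots,k\}\bigr).
\end{equation}
\end{corollary}

\begin{proof}
Choose $K<K'<\ext_p(m,\Lambda)$ and apply the proposition with $K'$. Write
$Y=\ell_p^D/N$ and fix a linear complement $Z$ of $N$. Approximate a basis of
$N$ by vectors with coordinates in $\mathbb Q+i\mathbb Q$, and let $N'$ be
their span. As the approximation improves, the quotient norm induced on $Z$ by
$N'$ converges to the one induced by $N$, uniformly on bounded sets. Hence
there is a linear map $J:Y\to X_p$ with
\[
 \frac K{K'}\|y\|\le\|Jy\|\le\|y\|\qquad(y\in Y).
\]
The function $J\circ F$ satisfies (i)--(iii). Since (ii) and (iii) hold at
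every point, they give \eqref{eq:transfer} for every $q$.
\end{proof}

It remains to bound two scalar extension norms from below.

\section{The Poisson transform of a multiplier}\label{sec:poisson}

\subsection{A bound on a sector}

For a bounded sequence $\mu$, define the entire function
\[
 M_\mu(w):=\e^{-w}\sum_{j\ge0}\mu(j)\frac{w^j}{j!}.
\]

\begin{lemma}\label{lem:poisson}
If $\|\mu\|_{(p)}<\infty$, then $|M_\mu(w)|\le\|\mu\|_{(p)}$ for all
$w\in\mathcal S_\omega$.
\end{lemma}

\begin{proof}
For $a\in\C$, consider the product function
\[
 f_{a,n}(x):=\prod_{j=1}^n\Bigl(1+\frac{ax_j}{\sqrt n}\Bigr).
\]
Since $\binom nj n^{-j}\le1/j!$, dominated convergence gives
\begin{equation}\label{eq:pairing-limit}
 \E\bigl[f_{b,n}\cdot\mu(\Delta)f_{a,n}\bigr]
 =\sum_{j=0}^n\mu(j)\binom nj\Bigl(\frac{ab}n\Bigr)^j
 \longrightarrow\e^{ab}M_\mu(ab).
\end{equation}
For small $s=s_1+is_2$, Taylor's formula gives
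\[
 \frac{|1+s|^p+|1-s|^p}2=1+\frac p2\bigl((p-1)s_1^2+s_2^2\bigr)+O(|s|^3).
\]
Therefore, with $a=a_1+ia_2$,
\begin{equation}\label{eq:norm-limit}
 \|f_{a,n}\|_p\longrightarrow
 \exp\Bigl(\tfrac12\bigl((p-1)a_1^2+a_2^2\bigr)\Bigr).
\end{equation}
Choose $b:=(p-1)a_1-ia_2$. Because $(p-1)(p'-1)=1$, the same computation shows
that $\|f_{b,n}\|_{p'}$ has the limit in \eqref{eq:norm-limit}. Moreover,
\[
 ab=(p-1)a_1^2+a_2^2+i(p-2)a_1a_2 .
\]
Hence $\|f_{a,n}\|_p\|f_{b,n}\|_{p'}\to\e^{\re(ab)}=|\e^{ab}|$. H\"older's
inequality and \eqref{eq:pairing-limit} now give
$|M_\mu(ab)|\le\|\mu\|_{(p)}$.

To identify the range of $ab$, take $a_1=\sqrt{\rho/(p-1)}\,\cos\theta$ and
$a_2=\sqrt\rho\,\sin\theta$ with $\rho\ge0$. Then
\[
 ab=\rho\Bigl(1+i\,\frac{p-2}{2\sqrt{p-1}}\,\sin2\theta\Bigr).
\]
Since $\tan\omega=|p-2|/(2\sqrt{p-1})$, these points fill
$\mathcal S_\omega$.
\end{proof}

\subsection{Extensions of the heat multiplier}

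Changing a multiplier below level $k$ changes its transform by $\e^{-w}$ times
a polynomial of degree less than $k$. A correction of this form that is
bounded on $\mathcal S_\omega$ must already be small when $w$ is a large
multiple of $k^{1-\sigma}$.

\begin{lemma}\label{lem:correction}
There is $A=A(p)\ge1$ with the following property. If $k\ge1$, $Q$ is a
polynomial of degree at most $k$, and $|\e^{-w}Q(w)|\le1$ on
$\mathcal S_\omega$, then
\[
 |\e^{-w}Q(w)|\le\exp\bigl(-ks^{1/\sigma}\bigr)
 \qquad\text{for }w=Aks,\quad0\le s\le1 .
\]
\end{lemma}

\begin{proof}
Choose $A\ge1$ with $A\cos\omega\ge2+\log(4A+3)$. On $[0,k]$ we have
$|Q|\le\e^k$. For $w\in\mathcal S_\omega$ with $|w|=Ak$,
Lemma~\ref{lem:growth} therefore gives
\[
 |\e^{-w}Q(w)|\le\e^{-Ak\cos\omega}\,\e^k(4A+3)^k\le\e^{-k}.
\]
Apply \eqref{eq:inward} with $\alpha=\omega$, $\nu=1/\sigma$ and $R=Ak$.
\end{proof}

\begin{proposition}\label{prop:heat-extension}
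For all $k\ge1$, $t>0$ and $0<s\le1$,
\begin{equation}\label{eq:heat-extension}
 \ext_p(m_t,\Lambda_k)\ge\e^{-Akts}-2\exp\bigl(-ks^{1/\sigma}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mu(j)=\e^{-tj}$ for $j\ge k$. We must bound $\|\mu\|_{(p)}$ from below
by the right-hand side of \eqref{eq:heat-extension}, so we may assume that
$\|\mu\|_{(p)}\le1$. Put $\tau=1-\e^{-t}\in(0,t]$. Then
\[
 M_\mu(w)=\e^{-\tau w}-\e^{-w}Q(w),
 \qquad
 Q(w):=\sum_{j<k}\bigl(\e^{-tj}-\mu(j)\bigr)\frac{w^j}{j!}.
\]
On $\mathcal S_\omega$ we have $|\e^{-\tau w}|\le1$, and $|M_\mu(w)|\le1$ by
Lemma~\ref{lem:poisson}. Hence $|\e^{-w}Q(w)|\le2$ there. Apply
Lemma~\ref{lem:correction} to $Q/2$, and then Lemma~\ref{lem:poisson} at the
point $w=Aks$:
\[
 \|\mu\|_{(p)}\ge|M_\mu(Aks)|
 \ge\e^{-Ak\tau s}-2\exp\bigl(-ks^{1/\sigma}\bigr).
\]
Since $\tau\le t$, the proposition follows.
\end{proof}

\section{Proof of Theorem A: failure of heat smoothing}

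\begin{proof}
The operator $\e^{-t\Delta}$ is an average of translations, so
$H_{X_p,q}(k,t)\le1$. Put $\varepsilon_k=k^{1-\sigma}t_k$ and
\[
 r_k:=\min\{\varepsilon_k^{-1/2},k^\sigma\},\qquad s_k:=r_kk^{-\sigma}\le1 .
\]
Then $r_k\to\infty$, and
\[
 kt_ks_k=\varepsilon_kr_k\longrightarrow0,
 \qquad
 ks_k^{1/\sigma}=r_k^{1/\sigma}\longrightarrow\infty .
\]
By \eqref{eq:transfer} and \eqref{eq:heat-extension},
$H_{X_p,q}(k,t_k)\to1$.

The choice $t_k=k^{-1+\sigma/2}$ is admissible and has $kt_k\to\infty$. Along
this sequence the right-hand side of \eqref{eq:conjecture} tends to zero, so
\eqref{eq:conjecture} is false.
\end{proof}

\begin{remark}[Nearly Hilbertian spaces]
Theorem~\ref{thm:A} applies for $p$ arbitrarily close to $2$. In
Appendix~\ref{app:hilbert} we use this to build one counterexample of type $2$
and of every cotype greater than $2$.
\end{remark}

\begin{remark}[The scalar problem]\label{rem:scalar}
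A natural way to attack \eqref{eq:conjecture} for scalar functions is to find
linear operators $T_n$ on $L_p(\Omega_n)$ of small norm that agree with
$\e^{-t\Delta}$ on the tail space. This cannot succeed for $p\ne2$. Averaging
the conjugates of $T_n$ by translations and coordinate permutations produces a
multiplier that agrees with $m_t$ on the tail and has no larger norm. By
Step~1 of Lemma~\ref{lem:cancellation},
$\sup_n\|T_n\|\ge\ext_p(m_t,\Lambda_k)$, and the latter tends to $1$ in the
regime of Theorem~\ref{thm:A}.
\end{remark}

\section{Proof of Theorem B: the sharp decay rate}

\begin{proposition}\label{prop:sharp-extension}
For all $k\ge1$ and $0<t\le1$,
\[
 \ext_p(m_t,\Lambda_k)\ge\e^{-3}\exp\bigl(-k(2At)^{1/(1-\sigma)}\bigr).
\]
\end{proposition}

\begin{proof}
Evaluating an extension at level $k$ gives $\ext_p(m_t,\Lambda_k)\ge\e^{-kt}$.
If $k\le3$, this is at least $\e^{-3}$. If $2At\ge1$, then
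$t\le(2At)^{1/(1-\sigma)}$, and the claim follows again.

Assume now that $k\ge4$ and $2At<1$. Set
\[
 s:=\max\bigl\{(2At)^{\sigma/(1-\sigma)},(4/k)^\sigma\bigr\}\le1,
 \qquad
 v:=ks^{1/\sigma}=\max\bigl\{k(2At)^{1/(1-\sigma)},4\bigr\}.
\]
Since $s^{(1-\sigma)/\sigma}\ge2At$, we have $Akts\le v/2$. Since $v\ge4$, we
have $2\e^{-v/2}\le1/2$. Therefore \eqref{eq:heat-extension} gives
\[
 \ext_p(m_t,\Lambda_k)\ge\e^{-v/2}-2\e^{-v}\ge\tfrac12\e^{-v/2}
 \ge\tfrac12\e^{-2}\exp\bigl(-\tfrac12k(2At)^{1/(1-\sigma)}\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The upper bound is Proposition~\ref{prop:classical}. The lower bound follows
from \eqref{eq:transfer} and Proposition~\ref{prop:sharp-extension}.
\end{proof}

\part{The Laplacian on high and low levels}

\section{Proof of Theorem C: the Laplacian on tail spaces}

\begin{proof}
Let $X$ be a quotient of $\ell_p$, and let $F\in L_p^{\ge k}(\Omega_n;X)$.
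The function $\Delta F$ belongs to the same tail space, and
$F=\int_0^\infty\e^{-t\Delta}\Delta F\,dt$. By
Proposition~\ref{prop:classical} and the semigroup property,
\[
 \|F\|_p\le
 \Bigl(\int_0^1\exp\bigl(-ckt^{1/(1-\sigma)}\bigr)\,dt
 +\sum_{j\ge1}\e^{-ckj}\Bigr)\|\Delta F\|_p
 \le Ck^{\sigma-1}\|\Delta F\|_p .
\]
This is the lower bound for $\lambda_{X,p}(k)$.

For the upper bound, put $t=k^{\sigma-1}$. Then $kt^{1/(1-\sigma)}=1$, so
Proposition~\ref{prop:sharp-extension} gives $\ext_p(m_t,\Lambda_k)>c_0$ for
some $c_0=c_0(p)>0$. Let $F:\Omega_n\to X_p$ be the function given by
Corollary~\ref{cor:universal} with $K=c_0$, and set $U:=\e^{-t\Delta}F$. Then
$U$ belongs to the $k$th tail space, and $\|U(x)\|\ge c_0$ for every $x$.

The disc of center $t$ and radius $t\sin\varphi$ lies in $\mathcal S_\varphi$.
By \eqref{eq:LP} and Cauchy's estimate, the multiplier $\mu(j)=j\e^{-tj}$
satisfies $\|\mu\|_{(p)}\le1/(t\sin\varphi)$. Property (ii) of
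Proposition~\ref{prop:lifting} now gives
\[
 \|\Delta U(x)\|=\|\mu(\Delta)F(x)\|\le\frac{k^{1-\sigma}}{\sin\varphi}
 \qquad(x\in\Omega_n).
\]
Hence $\lambda_{X_p,q}(k)\le k^{1-\sigma}/(c_0\sin\varphi)$ for every $q$.
\end{proof}

\section{Preparatory estimates for Theorem D}

In the Bernstein--Markov problem the low levels are prescribed and the high
ones are free. The correction to the Poisson transform is then small near the
origin, and we propagate this smallness outward.

\begin{proposition}\label{prop:bernstein-extension}
Let $k\ge1$. If $\mu(j)=j$ for $0\le j\le k$, then
$\|\mu\|_{(p)}\ge k^{1+\sigma}/120$.
\end{proposition}

\begin{proof}
Assume that $K:=\|\mu\|_{(p)}$ is finite. Then $K\ge\mu(k)=k$, and for $j>k$,
\[
 |\mu(j)-j|\le K+j\le\frac{2Kj}k .
\]
Since $\e^{-w}\sum_{j\ge0}jw^j/j!=w$, we have, for $\re w\ge0$,
\begin{align*}
 |M_\mu(w)-w|
 &=\Bigl|\e^{-w}\sum_{j>k}(\mu(j)-j)\frac{w^j}{j!}\Bigr|
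 \le\frac{2K|w|}k\sum_{j\ge k}\frac{|w|^j}{j!}\\
 &\le\frac{2K|w|}k\,\e^{|w|}\,\frac{|w|^k}{k!}
 \le\frac{2K|w|}k\,\e^{|w|}\Bigl(\frac{\e|w|}k\Bigr)^k .
\end{align*}
At $|w|=k/20$ the last expression equals $(K/10)(\e^{21/20}/20)^k$, which is
at most $K\e^{-k}$.

Define
\[
 u(w):=\frac{M_\mu(w)-w}{2(w+K)}.
\]
On $\mathcal S_\omega$ we have $|w+K|\ge\max\{|w|,K\}$. By
Lemma~\ref{lem:poisson}, $|u|\le1$ on $\mathcal S_\omega$. By the preceding
estimate, $|u|\le\e^{-k}$ on $\mathcal S_\omega\cap\{|w|=k/20\}$. On the other
hand,
\[
 |u(3K)|\ge\frac{3K-K}{8K}=\frac14 .
\]
Since $3K\ge k/20$, inequality \eqref{eq:outward} yields
\[
 k\Bigl(\frac k{60K}\Bigr)^{1/\sigma}\le\log4<2 .
\]
Thus $K\ge k^{1+\sigma}/(60\cdot2^\sigma)\ge k^{1+\sigma}/120$.
\end{proof}

The matching upper bound is a Markov inequality at a corner, as used in
\cite{EI}. We include a proof.

\begin{proposition}\label{prop:bernstein-upper}
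If $X$ is a quotient of $\ell_p$ and $F:\Omega_n\to X$ has degree at most
$k\ge1$, then $\|\Delta F\|_p\le\e^4k^{1+\sigma}\|F\|_p$.
\end{proposition}

\begin{proof}
Normalize $\|F\|_p=1$ and put $u(z)=\e^{-z\Delta}F$. As a polynomial in
$\e^{-z}$, this function has degree at most $k$ and is bounded by $1$ on
$[0,1]$. Lemma~\ref{lem:growth} gives
\[
 \|u(z)\|_p\le(4\e+3)^k\le\e^{3k}\qquad(|z|\le1).
\]
The part of the open unit disc outside $\mathcal S_\varphi$ is
\[
 \Bigl\{0<|z|<1:\ |\arg(-z)|<\frac\pi2(1+\sigma)\Bigr\}.
\]
The map $\xi=i(-z)^{1/(1+\sigma)}$ sends it conformally onto the upper
half-disc. There the subharmonic function $\log\|u\|_p$ is at most $0$ on the
diameter, by \eqref{eq:LP}, and at most $3k$ on the semicircle. The harmonic
measure of the semicircle at $\xi$ is
\[
 \frac2\pi\arg\frac{1+\xi}{1-\xi}\le\frac4\pi\arctan|\xi|\le\frac4\pi|\xi| .
\]
Consequently,
\[
 \|u(z)\|_p\le\exp\bigl(4k|z|^{1/(1+\sigma)}\bigr)\qquad(|z|\le1);
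\]
inside $\mathcal S_\varphi$ this follows directly from \eqref{eq:LP}.
Cauchy's estimate on the circle $|z|=k^{-(1+\sigma)}$ gives
$\|\Delta F\|_p=\|u'(0)\|_p\le\e^4k^{1+\sigma}$.
\end{proof}

\section{Proof of Theorem D: Bernstein--Markov constants}

\begin{proof}
The lower bound follows from the second inequality in \eqref{eq:transfer} and
Proposition~\ref{prop:bernstein-extension}. The upper bound is
Proposition~\ref{prop:bernstein-upper}.
\end{proof}

\appendix
\section{A nearly Hilbertian counterexample}\label{app:hilbert}

By Kwapie\'n's theorem \cite{Kwapien2}, a space of type $2$ and cotype $2$ is
isomorphic to a Hilbert space. Such a space satisfies \eqref{eq:conjecture}
for $q=2$. No weaker assumption on the type and cotype exponents suffices.

\begin{theorem}
There is a Banach space $X$ of type $2$ and of cotype $r$ for every $r>2$ such
that \eqref{eq:conjecture} fails for every $1\le q\le\infty$.
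\end{theorem}

\begin{proof}
Put $p_j=2+1/j$. By the proof of Theorem~\ref{thm:A}, there are $k_j$ and
$t_j$ with
\[
 k_jt_j\ge j,\qquad\ext_{p_j}(m_{t_j},\Lambda_{k_j})>\tfrac12 .
\]
Let $Y_j$ be the finite-dimensional quotient of $\ell_{p_j}$ given by
Proposition~\ref{prop:lifting} with $K=1/2$, and set
$X:=(\bigoplus_jY_j)_{\ell_2}$. Then $H_{X,q}(k_j,t_j)\ge1/2$ for all $j$ and
$q$, so \eqref{eq:conjecture} fails.

The spaces $\ell_p$ with $2\le p\le3$ have uniformly bounded type $2$
constants. Such a bound passes to quotients and to $\ell_2$-sums. Hence $X$
has type $2$.

For $p\ge2$, Clarkson's inequality
\[
 \Bigl\|\frac{a+b}2\Bigr\|^p+\Bigl\|\frac{a-b}2\Bigr\|^p
 \le\frac{\|a\|^p+\|b\|^p}2
\]
passes from $\ell_p$ to its quotients, by lifting $a$ and $b$. Let
$(\varepsilon_l)$ be independent uniform signs. By induction,
$\E\|\sum_l\varepsilon_ly_l\|^{p_j}\ge\sum_l\|y_l\|^{p_j}$ in $Y_j$. Fix
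$r>2$. By Kahane's inequality, the spaces $Y_j$ with $p_j\le r$ have uniformly
bounded cotype $r$ constants. The remaining spaces are finitely many and
finite-dimensional. Let $C_r$ be a common bound. For $x_l=(x_{l,j})_j\in X$,
Minkowski's inequality gives
\[
 C_r^2\,\E\Bigl\|\sum_l\varepsilon_lx_l\Bigr\|^2
 \ge\sum_j\Bigl(\sum_l\|x_{l,j}\|^r\Bigr)^{2/r}
 \ge\Bigl(\sum_l\|x_l\|^r\Bigr)^{2/r}.
\]
Thus $X$ has cotype $r$.
\end{proof}

\end{document}
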